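\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\G}{\Gamma}
\newcommand{\back}{\backslash}
\newcommand{\cusp}{\mathrm{cusp}}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Orth}{O}
\DeclareMathOperator{\Uni}{U}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Mp}{Mp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\FJ}{FJ}

\begin{document}

\title[Cuspidal cohomology of hyperbolic manifolds]{The range of the cuspidal cohomology of congruence hyperbolic manifolds}
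\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the degrees in which non-compact congruence hyperbolic manifolds of dimension $n\geq4$ have cuspidal cohomology. In degree $k<(n-3)/3$ it vanishes at every level and for all coefficient systems. In each remaining degree $k\leq n/2$ it is nonzero on a congruence cover, with exactly one exception: degree $2$ for the commensurability class of $\Orth(9,1;\Z)$.

As an application, the rational homology in degrees below $(n-3)/3$ is carried by the cusps. We also show that for $n\geq7$ the optimal lower bound for the Laplace eigenvalue of a cusp form on these manifolds is $2n-6$.
\end{abstract}

\maketitle

\section{Introduction}

The cohomology of a non-compact arithmetic quotient of a symmetric space has a part which is visible at infinity and is described by Eisenstein series \cite{Ha}. The part represented by cusp forms is much harder to locate. A first problem is to decide in which degrees it occurs at all. In this paper we solve this problem for real hyperbolic space.

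\medskip

Let $V$ be a rational quadratic space of signature $(n,1)$ with $n\geq4$. Then $V$ is the sum of a hyperbolic plane and a positive definite space $V_0$. Let $G=\SO_0(V_\R)$, let $D$ be hyperbolic $n$-space, and let $\G\subset G$ be a congruence subgroup of $\SO(V)$. Every non-uniform arithmetic lattice in $\SO_0(n,1)$ is commensurable with a conjugate of such a group. For a finite dimensional representation $E$ of $G$ we write $H^k_{\cusp}(\G,E)$ for the space of classes on $X=\G\back D$ represented by harmonic cusp forms. By duality it suffices to consider $1\leq k\leq n/2$.

Every Betti number of $X$ in this range becomes positive on a congruence cover \cite{MR,BC}. In the middle degrees the cohomological representations are tempered, so square integrable harmonic forms are automatically cuspidal. In lower degrees they may be either cuspidal or residual. The nonexistence of singular cusp forms \cite{Li} decides such questions for groups of large rational rank, but here the rank is one. Bergeron, Millson and M\oe glin \cite{BMM} proved that for $k<n/3$ the group $H^k_{\cusp}(\G,E)$ is spanned by the cuspidal projections of totally geodesic cycles. Their theorem leaves open whether these projections are zero.

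Our main result is the following.

\begin{theorem}\label{main}
Let $n\geq4$ and $1\leq k\leq n/2$.
\begin{enumerate}
\item Suppose that $3k<n-3$, or that $(n,k)=(9,2)$ and $V$ is isometric to $x_1^2+\dots+x_9^2-x_{10}^2$. Then
\[
H^k_{\cusp}(\G,E)=0
\]
for every congruence subgroup $\G$ and every $E$.
\item In all other cases there is a congruence subgroup $\G$ with $H^k_{\cusp}(\G,\C)\neq0$.
\end{enumerate}
\end{theorem}

Roughly speaking, the cuspidal cohomology fills the middle third of the degrees. For example, cuspidal $H^1$ occurs exactly for $n\leq6$.

\medskip

{\it Homology and the cusps.}
In degrees $k\leq n/2$ the cuspidal cohomology is the kernel of the restriction to the boundary of the Borel--Serre compactification $\overline X$, see Lemma~\ref{interior}. Hence we obtain

\begin{corollary}\label{cor}
Let $\G$ be a torsion-free congruence subgroup and let $3k<n-3$. Then $H^k(X,E)\to H^k(\partial\overline X,E)$ is injective for every $E$, and $H_k(\partial\overline X,\Q)\to H_k(X,\Q)$ is surjective.
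\end{corollary}

Thus for $n\geq7$ the unipotent elements of $\G$ generate a subgroup of finite index in its abelianization. Taking $E=\mathfrak{so}(n+1,1)$ or $\mathfrak{sl}_{n+1}$, we see that all these manifolds are infinitesimally rigid relative to their cusps, both conformally and projectively. Since the cusp groups are amenable, the $\ell^1$-seminorm vanishes on $H_k(X,\R)$ for $0<3k<n-3$.

The congruence hypothesis cannot be dropped. By \cite{BHW}, some subgroup of finite index in $\G$ retracts onto the fundamental group of a closed orientable totally geodesic surface. The class of this surface has positive seminorm, so for $n\geq10$ such a subgroup is never a congruence subgroup.

\medskip

{\it Small eigenvalues.}
Bergeron and Clozel \cite{BC} showed that the first nonzero eigenvalue of the Laplacian on $L^2(X)$ is at least $n-2$, and this value is attained \cite{BLS}. For cusp forms the correct bound is about twice as large.

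\begin{theorem}\label{selberg}
Let $n\geq7$. The Laplace eigenvalue of a Maass cusp form for a congruence subgroup $\G$ is at least $2n-6$. For every $V$ this value is attained for some $\G$.
\end{theorem}

{\it The method.}
By the tower property of Rallis \cite{Ra}, the constant term of a theta lift to $\Orth(V)$ is the theta lift to $\Orth(V_0)$. Funke and Millson \cite{FM} proved the cohomological form of this statement, identified the harmonic coefficients which appear for $V_0$, and deduced that some special classes are nonzero at the boundary. For the vanishing theorem we need this for every nonzero class. We first show that a cuspidal class comes from a holomorphic Siegel cusp form of genus $k$. For cohomology classes this step is due to \cite{BMM}. We give a different proof, which covers Maass forms as well and uses the twisting argument of Luo, Rudnick and Sarnak \cite{LRS}. The conservation relation then shows that the Siegel form lifts locally to every quadratic space of dimension at least $3k+4$ and of the right parity. This is the source of the bound in Theorem~\ref{main}.

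For the non-vanishing we need Siegel cusp forms for which this local bound is attained. We find them among the Fourier--Jacobi coefficients of forms in the Arthur packets of the Ikeda lifts \cite{Ik}. We mention that a statement related to Corollary~\ref{cor} is known for divisors in signature $(n,2)$: for $n\geq10$ the Baily--Borel compactification has Picard number one \cite{LY}.

Like \cite{BC,BMM}, we rely on Arthur's classification \cite{Ar}. Its last outstanding hypotheses are established in the preprints \cite{AGIKMS,HD}.

\section{Basic notations}

\subsection{Congruence subgroups}
We set $m=\dim V=n+1$ and $\rho=(n-1)/2$. A congruence subgroup is a subgroup of $G\cap\SO(V)(\Q)$ which contains, with finite index, the group of all elements of $G$ that preserve a fixed lattice in $V$ and act trivially on it modulo some integer.

Extension by zero turns a cusp form on $\G\back G$ into one on $\Orth(V)(\Q)\back\Orth(V)(\A)$. Conversely, $\Orth(V)(\A)=\Orth(V)(\Q)\,G\,\Orth(V)(\A_f)$. Hence a nonzero adelic cusp form has a translate under $\Orth(V)(\A_f)$ which restricts to a nonzero cusp form on some $\G\back G$.

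\subsection{Representations of $G$}\label{reps}
Let $K=\SO(n)$, and let $MAN$ be a minimal parabolic subgroup of $G$, with $M=\SO(n-1)$. For a highest weight $\nu$ of $M$ we denote the normalized principal series by $I(\nu,s)$. For $s>0$ we let $J(\nu,s)$ be its Langlands quotient, with $J(0,\rho)$ the trivial representation. If $\nu$ has fewer than $\rho$ nonzero entries, then $J(\nu,s)$ contains the $K$-type $\nu$, and every $K$-type $\nu'$ in it satisfies $\nu_i'\geq\nu_i$ for the nonzero entries of $\nu$. The representation $J(0,s)$ corresponds to the Laplace eigenvalue $\rho^2-s^2$.

We recall the following from \cite[VI.4]{BW}. Let $E$ be irreducible, and let $\lambda$ be the highest weight of $E^*$. In degree $k<\rho$, a unitary representation with nonzero $(\mathfrak g,K)$-cohomology for $E$ exists only if $\lambda_{k+1}=0$. The only irreducible one is then
\begin{equation}\label{coh}
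J(\nu,\rho-k),\qquad \nu=(\lambda_1+1,\dots,\lambda_k+1,0,\dots,0).
\end{equation}
It is the unique irreducible submodule of $I(\nu,k-\rho)$, and the quotient has no cohomology in degrees $\leq k$. For $\rho\leq k\leq n/2$ the unitary representations with cohomology in degree $k$ are tempered.

\subsection{Restriction to the boundary}
The next lemma is well known, compare \cite{Ha}.

\begin{lemma}\label{interior}
For $k\leq n/2$ the kernel of $H^k(X,E)\to H^k(\partial\overline X,E)$ is $H^k_{\cusp}(\G,E)$.
\end{lemma}

\begin{proof}
We may assume that $\G$ is neat and $E$ is irreducible. The cohomology of a boundary torus is $H^\bullet(\mathfrak n,E)$, and restriction is given by the constant term. So cuspidal classes lie in the kernel.

A class in the kernel has a representative with compact support, hence also a square integrable harmonic one. It therefore suffices to show that restriction is injective on residual harmonic forms. Residual representations are not tempered \cite{Wa}, so we are in the situation \eqref{coh}. The constant terms embed the $J(\nu,\rho-k)$-isotypic part of the residual spectrum into a sum of copies of $I(\nu,k-\rho)$. This embedding is injective on $H^k$, as its cokernel has no cohomology in degree $k-1$. By Shapiro's lemma and Kostant's theorem \cite[III.3]{BW}, the degree $k$ cohomology of these induced representations is a direct summand of the sum of the groups $H^k(\mathfrak n,E)$ over the cusps.
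\end{proof}

\section{Review of $L$-functions and the theta correspondence}

In this section we state the results from the literature which we use. Throughout, $S$ is a sufficiently large finite set of places containing $\infty$.

\subsection{Standard $L$-functions}
Let $\sigma$ be an irreducible cuspidal representation of $\Orth(V)(\A)$.

\smallskip
(L1) (\cite{Ar}; for non-quasi-split groups see \cite{BC} and \cite[\S3]{BMM}.) There is a parameter $\boxplus_i\tau_i[d_i]$, with $\tau_i$ self-dual unitary cuspidal on $\GL(n_i)$ and $\sum n_id_i=2\lfloor m/2\rfloor$, which gives the Satake parameters and the infinitesimal character of $\sigma$. Explicitly, put
\[
[d]=\{\tfrac{d-1}2,\tfrac{d-3}2,\dots,-\tfrac{d-1}2\}.
\]
Then for every Dirichlet character $\eta$,
\begin{equation}\label{factor}
L^S(z,\sigma\times\eta)=\prod_i\prod_{j\in[d_i]}L^S(z-j,\tau_i\otimes\eta).
\end{equation}
The infinitesimal character of $\sigma_\infty$, as a multiset of $2\lfloor m/2\rfloor$ numbers, is the union of the strings $a+[d_i]$, where $a$ runs through the infinitesimal character of $\tau_{i,\infty}$.

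\smallskip
(L2) (\cite{Ya}.) If $\eta^2\neq1$, the completed function $L(z,\sigma\times\eta)$ is entire. Its local factors have no zeros and are multiplicative with respect to the Langlands classification.

\smallskip
(L3) (\cite{Ro}, see also \cite[Theorem 13.5]{Ka}.) If $\tau$ belongs to a holomorphic newform of even weight, then $L(\frac12,\tau\otimes\eta)\neq0$ for all but finitely many $\eta$ which are unramified outside $S$.

\smallskip
We also use the results of Jacquet and Shalika that the $L$-function of a unitary cuspidal representation of $\GL(n_i)$ converges absolutely for $\operatorname{Re}z>1$ and has no zero with $\operatorname{Re}z\geq1$.

\subsection{The local correspondence}
For a quadratic space $W$ we let $\omega_{W,k}$ be the Weil representation of $\Orth(W)\times\Mp_{2k}$ on $\mathcal S(W^k)$ for the standard additive character. Representations of $\Mp_{2k}$ are taken to be genuine if $\dim W$ is odd, and to factor through $\Sp_{2k}$ otherwise. An irreducible local representation \emph{lifts to $W$} if it is a quotient of $\omega_{W,k}$.

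Over $\Q_p$ there are two Witt towers with a given discriminant and parity of dimension. We call them \emph{companions}. Their anisotropic spaces have dimensions $\{0,4\}$, $\{2,2\}$ or $\{1,3\}$. An irreducible representation of $\Mp_{2k}(\Q_p)$ lifts exactly to the spaces of dimension at least $w^+$ in one tower and at least $w^-$ in the other, and by \cite{SZ}
\begin{equation}\label{conservation}
w^++w^-=4k+4.
\end{equation}

\begin{lemma}\label{bound}
If $\pi$ is an irreducible representation generated by a holomorphic Siegel cusp form of genus $k$, then $k\leq w^\pm\leq3k+4$ for every $\pi_p$.
\end{lemma}

\begin{proof}
The cusp form has a nonzero Fourier coefficient at a nonsingular $k\times k$ matrix $T$. If $\pi_p$ lifts to $W$, the $T$-twisted Jacquet module of $\omega_{W,k}$ is therefore nonzero. Thus $W$ represents $T$, and $\dim W\geq k$. Now apply \eqref{conservation}.
\end{proof}

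Over $\R$, suppose that $\sigma_\infty\otimes\pi_\infty$ is an irreducible quotient of $\omega_{V,k}$ and that $2k<n$. By \cite{Pr}, the infinitesimal character of $\sigma_\infty$ is obtained from that of $\pi_\infty$ by appending $(\rho-k,\rho-k-1,\dots)$.

The $\Orth(n)\times\Orth(1)$-types in $\omega_{V,k}$ are the $\nu\otimes\sgn^e$, where $\nu$ has at most $k$ nonzero entries and $e\in\{0,1\}$. Such a type has degree $|\nu|+e$. By \cite{Ho}, a type of minimal degree in $\sigma_\infty$ occurs in the joint harmonics. This means that $\nu$ has at most $k-e$ nonzero entries, and then $\pi_\infty$ contains the $\Uni(k)$-type
\begin{equation}\label{harmonics}
(\rho+\nu_1,\dots,\rho+\nu_{k-1},\rho+\nu_k-e).
\end{equation}

\subsection{The global correspondence}
We write $\theta_j(\sigma)$ for the global lift to $\Mp_{2j}$, and $\theta_W(\pi)$ for the global lift to $\Orth(W)$. We let $\chi_W$ be the discriminant character of $W$.

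\smallskip
(T1) (\cite[Theorem 1.1]{GJS}.) If $L^S(z,\sigma)$ has a pole at $z=m/2-j>0$, then $\theta_j(\sigma\otimes\varepsilon)\neq0$ for some automorphic sign character $\varepsilon$ of $\Orth(V)(\A)$.

\smallskip
(T2) (\cite{Mo1,JS}, see also \cite[\S2]{GJS}.) Let $j$ be minimal with $\pi=\theta_j(\sigma)\neq0$. Then $\pi$ is irreducible and cuspidal, and $\theta_V(\pi)=\sigma$. By the tower property \cite{Ra} we thus have $\theta_{V_0}(\pi)=0$. Moreover, for $2j<m$,
\begin{equation}\label{unram}
L^S(z,\sigma)=L^S(z,\pi\times\chi_V)\prod_{i\in[m-1-2j]}\zeta^S(z-i).
\end{equation}

(T3) (The Rallis inner product formula, see \cite[\S11]{GQT} and \cite{Ya}.) Let $W$ be $V$ or $V_0$, with $\dim W>2k+2$. Let $\pi$ be an irreducible cuspidal representation of $\Mp_{2k}(\A)$ with $\pi_\infty$ in the discrete series. If $W=V$, assume that $\theta_{V_0}(\pi)=0$. Suppose that
\begin{itemize}
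\item[(a)] $L^S(z,\pi\times\chi_W)$ converges absolutely at $z=\frac12\dim W-k$;
\item[(b)] $\pi_p$ lifts to $W_p$ for every prime $p$;
\item[(c)] there are $\varphi_\infty\in\mathcal S(W_\R^k)$ and $f_\infty\in\pi_\infty$ with
\[
\int_{\Sp_{2k}(\R)}\langle\omega(h)\varphi_\infty,\varphi_\infty\rangle\,\overline{\langle\pi_\infty(h)f_\infty,f_\infty\rangle}\,dh\neq0.
\]
\end{itemize}
Then some theta lift with archimedean data $\varphi_\infty,f_\infty$ is nonzero, and it is a cusp form on $\Orth(W)$.

\section{The vanishing theorem}

In this section we prove the following statement.

\begin{theorem}\label{vanishing}
Let $k\geq1$ and $m\geq3k+4$. If $m=3k+4$, assume that there is no prime $p$ for which the companion tower of $V_p$ contains a space of dimension $k$. Suppose that $\nu$ has exactly $k$ nonzero entries, or that $k=1$ and $\nu=0$. Then $J(\nu,\rho-k)$ does not occur in the cuspidal spectrum of any congruence subgroup.
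\end{theorem}

We argue by contradiction. Let $\sigma$ be an irreducible cuspidal representation of $\Orth(V)(\A)$ such that $\sigma_\infty|_G$ contains $J(\nu,s)$, where
\[
s=\rho-k\geq\tfrac{k+2}2\geq\tfrac32.
\]
We put $d=2s+1=m-1-2k$. The infinitesimal character of $\sigma_\infty$ is
\begin{equation}\label{Xi}
\Xi=\{\pm(\nu_i+\rho-i):1\leq i\leq k\}\cup[d],
\end{equation}
with one more zero if $m$ is even. It is contained in $s+\Z$. Let $x_0\in\{\frac12,1\}$ be the smallest positive element of $s+\Z$. Since $\nu_i+\rho-i\geq s>x_0$ for $i\leq k$, we see that
\begin{equation}\label{multone}
x_0\text{ has multiplicity one in }\Xi.
\end{equation}

\subsection{The parameter of $\sigma$}

\begin{lemma}\label{block}
The parameter of $\sigma$ contains a summand $\chi[d']$ with $\chi^2=1$ and $d'\geq d$. All other summands have $d_i\leq k$.
\end{lemma}

\begin{proof}
As a representation of $\Orth(n,1)$, the component $\sigma_\infty$ is the Langlands quotient attached to a character $\eta_\infty|\cdot|^s$ of $\R^\times$, with $\eta_\infty^2=1$, and a representation of $\Orth(n-1)$. Let $\eta$ be a Dirichlet character with archimedean component $\eta_\infty$ which is unramified outside $S$ and highly ramified at all primes in $S$. There are infinitely many such characters. We have $\eta^2\neq1$, and the Euler factors of all $\tau_i\otimes\eta$ at the primes in $S$ are trivial. By (L3) we may also assume that $L(\frac12,\tau_i\otimes\eta)\neq0$ whenever $\tau_i$ belongs to a holomorphic newform of even weight.

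The archimedean factor of $L(z,\sigma\times\eta)$ contains $\Gamma_\R(z-s)$, so it has a pole at $z=s$. By (L2) we get $L^S(s,\sigma\times\eta)=0$. By \eqref{factor} there are $i$ and $j\in[d_i]$ with
\begin{equation}\label{zero}
L^S(s-j,\tau_i\otimes\eta)=0.
\end{equation}
This forces $s-j\leq\frac12$, hence $d_i\geq d-1\geq3$. As $3(d-1)=3m-6k-6>m$, we have $n_i\leq2$.

Suppose $n_i=2$, and let $\{\pm a\}$ be the infinitesimal character of $\tau_{i,\infty}$. Both strings $\pm a+[d_i]$ lie in $\Xi$. So $a$ is real, and we take $a\geq0$. The number $b=\frac{d_i-1}2-a$ lies in $s+\Z$. If $b>0$, both strings contain $x_0$, contrary to \eqref{multone}. Hence $a\geq\frac{d_i-1}2\geq1$. It follows that $\tau_i$ belongs to a holomorphic newform of weight $2a+1$, with gamma factor $\Gamma_\C(z+a)$. This factor is finite at $z=s-j$, because $s-j+a\geq s>0$. The functional equation therefore excludes \eqref{zero} if $s-j\leq0$. If $s-j=\frac12$, then $a+j\in s+\Z$ shows that the weight is even, and \eqref{zero} contradicts the choice of $\eta$.

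Thus $\tau_i=\chi$ is a character with $\chi^2=1$. Now $j\in\Xi\subset s+\Z$, so $s-j\leq0$ and $d'=d_i\geq d$.

By \eqref{multone}, any other summand $\tau_l[d_l]$ with $n_l=1$ has $d_l=1$. If $n_l\geq2$, then $2d_l\leq m-d=2k+1$.
\end{proof}

\subsection{The associated Siegel cusp form}

\begin{lemma}\label{descent}
After twisting $\sigma$ by a character which is trivial on $G$, the first nonzero theta lift of $\sigma$ is $\pi=\theta_k(\sigma)$. The Euler product $L^S(z,\pi\times\chi_V)$ converges absolutely for $\operatorname{Re}z>\frac{k+1}2$.
\end{lemma}

\begin{proof}
Write $d'=m-1-2k'$, so that $0\leq k'\leq k$. By Lemma~\ref{block}, the function $L^S(z,\sigma\times\chi)$ is the product of $\prod_{i\in[d']}\zeta^S(z-i)$ and an Euler product which converges absolutely for $\operatorname{Re}z>\frac{k+1}2$. So it has a pole at $z=\frac{d'+1}2=m/2-k'$. We twist $\sigma$ by the composition of $\chi$ with the spinor norm, and then by the sign character of (T1). The first occurrence index $j$ of the result is at most $k'$.

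We have $j\geq1$, since $\sigma$ is not the trivial representation. The $K$-type $\nu$ occurs in $\omega_{V,j}$, so $\nu$ has at most $j$ nonzero entries. Under either hypothesis on $\nu$ we conclude that $j=k'=k$. The last assertion now follows from \eqref{unram}.
\end{proof}

\begin{lemma}\label{holomorphic}
The component $\pi_\infty$ is the holomorphic discrete series with lowest $\Uni(k)$-type $(\rho+\nu_1,\dots,\rho+\nu_k)$.
\end{lemma}

\begin{proof}
Choose $e$ minimal such that $\nu\otimes\sgn^e$ occurs in $\sigma_\infty$. Any $K$-type $\nu'\neq\nu$ of $\sigma_\infty$ has $|\nu'|\geq|\nu|+1$. Hence $\nu\otimes\sgn^e$ has minimal degree, and $\pi_\infty$ contains the type $\Lambda$ given by \eqref{harmonics}. By \eqref{Xi}, the infinitesimal character of $\pi_\infty$ is $(\nu_i+\rho-i)_{i\leq k}$. Since $\pi_\infty$ is unitary, computing the Casimir operator on $\Lambda$ gives Parthasarathy's inequality
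\begin{equation}\label{dirac}
\sum_{i=1}^k(\nu_i+\rho-i)^2\leq\sum_{i=1}^k(\Lambda_i-i)^2,
\end{equation}
with equality exactly if $\Lambda$ is annihilated by the lowering operators.

If $\nu$ has $k$ nonzero entries, then $e=0$ by the condition for the joint harmonics. If $k=1$, $\nu=0$ and $e=1$, then \eqref{dirac} reads $(\rho-1)^2\leq(\rho-2)^2$, which is false. So $e=0$ in both cases, and \eqref{dirac} is an equality. Thus $\pi_\infty$ is the lowest weight module generated by $\Lambda$. It lies in the discrete series because $\rho>k$.
\end{proof}

\subsection{The lift to $V_0$}

\begin{proof}[Proof of Theorem~\ref{vanishing}]
We check the hypotheses of (T3) for $W=V_0$. Its dimension is $m-2\geq3k+2>2k+2$, and $\chi_{V_0}=\chi_V$. Condition (a) holds by Lemma~\ref{descent}, since $\frac{m-2}2-k=s>\frac{k+1}2$.

For (b), let $w^+$ refer to the tower of $V_p$. By Lemmas~\ref{holomorphic} and~\ref{bound} we have $w^-\geq k$. If $m=3k+4$, our assumption even gives $w^->k$. In both cases \eqref{conservation} yields $w^+<m$. By parity $w^+\leq m-2$, so $\pi_p$ lifts to $V_{0,p}$.

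For (c), the Weil representation of the compact dual pair $\Orth(n-1)\times\Mp_{2k}(\R)$ contains $\pi_\infty$ as a direct summand. Indeed, the Gaussian times a pluriharmonic polynomial of type $\nu$ is a lowest weight vector of the type found in Lemma~\ref{holomorphic}. Take $\varphi_\infty$ to be the image of a vector $f_\infty\neq0$ under an isometric embedding. The integral in (c) is then the integral of $|\langle\pi_\infty(h)f_\infty,f_\infty\rangle|^2$, which is positive.

Hence $\theta_{V_0}(\pi)\neq0$. This contradicts (T2).
\end{proof}

\subsection{The borderline dimension}

\begin{lemma}\label{border}
Let $m=3k+4$. Unless $k=2$ and $V\simeq x_1^2+\dots+x_9^2-x_{10}^2$, there is a prime $p$ such that the companion tower of $V_p$ contains a space of dimension $k$. In the excluded case there is no such prime.
\end{lemma}

\begin{proof}
Note that $k\equiv m\pmod 2$. For $k\geq3$ every tower of this parity contains a space of dimension $k$.

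For $k=2$ the companion tower contains a plane unless $V_p$ is a sum of hyperbolic planes. By the Hasse--Minkowski theorem, at most one space of signature $(9,1)$ is split at all primes. The excluded space has this property, since a sum of eight squares is split over every $\Q_p$.

For $k=1$ the even Clifford algebra of a space of signature $(6,1)$ is not split over $\R$. So it is not split over some $\Q_p$. There the anisotropic kernel of $V_p$ has dimension $3$, and the companion tower begins with a line.
\end{proof}

Theorem~\ref{main}(1) follows from \eqref{coh}, Theorem~\ref{vanishing} and Lemma~\ref{border}. Together with Lemma~\ref{interior} it gives Corollary~\ref{cor}.

\section{Siegel cusp forms with a small local component}

We now construct cusp forms for which the bounds of Lemma~\ref{bound} are attained. We begin in even genus, where the metaplectic group is not needed, and then descend.

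\subsection{A local Arthur packet}
Let $g\geq4$ be even, and let $U$ be the split quadratic space of dimension $g$ over $\Q_p$. We write $S_a$ for the irreducible $a$-dimensional representation of $\SL_2(\C)$. In a local parameter $S_a\boxtimes S_b$ the second factor is the Arthur $\SL_2$. Consider the following two parameters for $\Sp_{2g}(\Q_p)$:
\[
\psi_0=1\oplus(S_1\boxtimes S_{g-1})\oplus(S_1\boxtimes S_{g+1}),\qquad
\psi_1=1\oplus(S_2\boxtimes S_g).
\]
We denote by $\Jac_x$ the part of the normalized Jacquet module for the Levi subgroup $\GL_1\times\Sp_{2g-2}$ on which $\GL_1$ has the exponent $|\cdot|^x$.

The two packets are described by M\oe glin \cite{Mo2}, see also \cite[\S\S6--7]{Xu}. Let $\delta(\epsilon)$ be the discrete series with $L$-parameter $S_1\oplus S_{g-1}\oplus S_{g+1}$ and signs $\epsilon=(\epsilon_1,\epsilon_{g-1},\epsilon_{g+1})$ of product $1$. Let $\widehat\delta(\epsilon)$ be its Aubert dual.

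\smallskip
(M1) The packet of $\psi_0$ consists of the $\widehat\delta(\epsilon)$. If $\epsilon_{g-1}=\epsilon_{g+1}$, then $\Jac_{g/2}\delta(\epsilon)\neq0$, and hence $\Jac_{-g/2}\widehat\delta(\epsilon)\neq0$.

\smallskip
(M2) The packet of $\psi_1$ consists of the two $\widehat\delta(\epsilon)$ with $\epsilon_{g-1}\neq\epsilon_{g+1}$ and of one further representation. Both characters of the component group $\Z/2\Z$ of $\psi_1$ occur in it.

\begin{lemma}\label{local}
The packet of $\psi_1$ contains a representation which lifts to $U$.
\end{lemma}

\begin{proof}
Choose a positive definite rational space $\mathbf U$ with $\mathbf U_p\simeq U$, and lift the automorphic character $\sgn_\infty\sgn_p$ of $\Orth(\mathbf U)(\A)$ to $\Sp_{2g}$. A linearly dependent $g$-tuple in $\mathbf U$ is fixed by a real reflection, so all singular Fourier coefficients of the lift vanish. The coefficient at the Gram matrix of a basis $x$ is
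\[
\int_{\Orth(\mathbf U)(\A)}\varphi(h^{-1}x)\sgn_\infty(h)\sgn_p(h)\,dh,
\]
which is nonzero for suitable $\varphi$. The lift is therefore nonzero, and it is cuspidal because only positive definite indices occur.

Its Satake parameters are those of $1\boxplus\chi_{\mathbf U}[g-1]\boxplus\chi_{\mathbf U}[g+1]$. By \cite[Theorem 1.5.2]{Ar}, the $p$-component $\xi$ of an irreducible summand lies in the packet of $\psi_0$. By construction, $\sgn\otimes\,\xi$ is a quotient of $\omega_{U,g}$. In view of (M1) and (M2) it remains to show that $\Jac_{-g/2}\xi=0$.

By \cite{Ku}, the Jacquet module of $\omega_{U,g}$ has a filtration with two steps. The quotient is $|\cdot|^{-g/2}\otimes\omega_{U,g-1}$. It has no $\sgn$-isotypic quotient, since the sign character of $\Orth(U)$ first occurs in genus $\dim U$, see \cite{Ra}. The submodule is induced from the stabilizer of an isotropic line in $U$, with the two groups $\GL_1$ acting through the regular representation. On a $\sgn$-isotypic quotient of the submodule, the exponent of $\GL_1$ is therefore, up to sign, the exponent of the Jacquet module of $\sgn$. This is $\pm(g/2-1)$. Hence $-g/2$ does not occur.
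\end{proof}

\subsection{Globalization}

\begin{proposition}\label{ikeda}
There is an irreducible cuspidal representation $\Pi$ of $\Sp_{2g}(\A)$ with the following properties.
\begin{enumerate}
\item $\Pi_\infty$ is the holomorphic discrete series of scalar weight $g+1$.
\item $\Pi_p$ lifts to $U$.
\item For almost all $v$, the component $\Pi_v$ is a subquotient of a representation unitarily induced from a unitary character of the Siegel parabolic.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix a prime $q\neq p$. There is a holomorphic newform $\tau$ of weight $g+2$ with trivial character such that $\tau_p$ and $\tau_q$ are the Steinberg representations, see e.g.\ \cite{Sh}. Consider the global parameter $\tau[g]\boxplus1$. Its localizations at $p$ and $q$ are of the form $\psi_1$. Its component group $\Z/2\Z$ maps isomorphically to the local one at $q$.

The packet at infinity is the Adams--Johnson packet for the Levi subgroups $\Uni(a,g-a)$ and the infinitesimal character $(g,\dots,1)$, see \cite{AMR}. It contains the representation in (1), which we take as $\Pi_\infty$. We take $\Pi_p$ from Lemma~\ref{local}. At the remaining places other than $q$ we take any members of the local packets, almost all of them unramified.

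By (M2) we can choose $\Pi_q$ so that the sign condition in the multiplicity formula \cite[Theorem 1.5.2]{Ar} holds. Then $\Pi$ occurs in the discrete spectrum. It is cuspidal since $\Pi_\infty$ is tempered \cite{Wa}. Finally, if $\tau_v$ has Satake parameters $\mu^{\pm1}$, then the unramified $\Pi_v$ is a constituent of the representation induced from $\mu\circ\det$. By Deligne's theorem $\mu$ is unitary.
\end{proof}

\subsection{Fourier--Jacobi descent}
Write $g=r+k$, and let $H$ be the unipotent radical of the parabolic subgroup with Levi factor $\GL_r\times\Sp_{2k}$. A nondegenerate symmetric $r\times r$ matrix $T$, which we also regard as a quadratic space, defines a character of the center of $H$. Let $\omega_T$ be the Weil representation of $H\rtimes\Mp_{2k}$ on $\mathcal S(T^k)$ with this central character. Over a $p$-adic field we have the exact functor
\[
\FJ_T(\Pi)=(\Pi\otimes\overline{\omega_T})_H.
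\]
We need two standard computations.

\begin{lemma}\label{FJ}
\begin{enumerate}
\item If $U=T\perp U'$, then $\FJ_T(\omega_{U,g})$ is, as a representation of $\Mp_{2k}$, a direct sum of copies of $\omega_{U',k}$.
\item If $I$ is unitarily induced from a unitary character of the Siegel parabolic, then so is $\FJ_T(I)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Write $\mathcal S(U^g)=\mathcal S(U^r)\otimes\mathcal S(U^k)$. Taking twisted coinvariants for the center of $H$ restricts the first variable to the set $\Omega$ of $r$-tuples with Gram matrix $T$. Over $x\in\Omega$ the group $H\rtimes\Mp_{2k}$ acts on
\[
\mathcal S(U^k)=\mathcal S(\langle x\rangle^k)\otimes\mathcal S((x^\perp)^k)
\]
by $\omega_T\otimes\omega_{U',k}$. The space $\Omega$ is totally disconnected, and the orbit map $\Orth(U)\to\Omega$ is surjective and has local sections. The claim follows.

(2) Let $Y$ be the isotropic $r$-space which defines $H$. We filter $I$ by the dimension of $L\cap Y$, where $L$ runs through the Lagrangian Grassmannian. The stabilizer of $L$ in the center $\operatorname{Sym}^2Y$ of $H$ is $(L\cap Y)\cdot Y$. Since $T$ is nondegenerate, only the open stratum $L\cap Y=0$ contributes. It is a single orbit of $H\rtimes\Sp_{2k}$.

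Induction in stages shows that its contribution is the tensor product of $\omega_T$ with a representation induced from a character of the Siegel parabolic of $\Mp_{2k}$. Before normalization this character has absolute value
\[
|\det|^{(g+1)/2}\,|\det|^{-r/2}=|\det|^{(k+1)/2},
\]
which is the square root of the modulus character.
\end{proof}

\begin{proposition}\label{siegel}
Let $k\geq1$, and let $U'$ be any quadratic space of dimension $k$ over $\Q_p$. There is an irreducible cuspidal representation $\pi$ of $\Mp_{2k}(\A)$, generated by a holomorphic form of scalar weight $(3k+4)/2$, such that $\pi_p$ lifts to $U'$. For every Dirichlet character $\chi$, the Euler product $L^S(z,\pi\times\chi)$ converges absolutely for $\operatorname{Re}z>\frac{k+1}2$.
\end{proposition}

\begin{proof}
Take $g=2k+2$ and $r=k+2$. The split space $U$ of dimension $g$ contains $U'\perp(-U')$, so we can write $U=T_p\perp U'$. Let $\Pi$ be as in Proposition~\ref{ikeda}.

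A holomorphic form in $\Pi$ has a nonzero Fourier coefficient at some positive definite rational matrix $B$. Since $\Pi_p$ lifts to $U$, we have $B\otimes\Q_p\simeq U$. By weak approximation, $B$ has a rational subspace $T$ with $T\otimes\Q_p\simeq T_p$. After a rational change of basis, $T$ is the upper left block of $B$. Thus some holomorphic form $F\in\Pi$ has a nonzero Fourier--Jacobi coefficient of index $T$.

The components of its theta decomposition are the functions
\[
h\longmapsto\int_{H(\Q)\back H(\A)}F(uh)\,\overline{\theta_T(uh;\Phi)}\,du,
\]
where $\theta_T(\cdot\,;\Phi)$ is a theta function of $\omega_T$ and $\Phi_\infty$ is the Gaussian. They are holomorphic cusp forms of genus $k$ and weight $g+1-r/2=(3k+4)/2$. Let $\pi$ be an irreducible summand of the representation which they generate. For every finite $v$, the component $\pi_v$ is a quotient of $\FJ_T(\Pi_v)$.

By Lemma~\ref{FJ}(1), $\pi_p$ lifts to $U'$. By Lemma~\ref{FJ}(2), the Satake parameters of $\pi_v$ have absolute value at most $v^{(k-1)/2}$ for almost all primes $v$. This gives the convergence.
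\end{proof}

\section{Nonvanishing}

\subsection{The archimedean integral}\label{arch}
Let $\varphi_\infty=\varphi_+\otimes\varphi_-$ according to the positive and negative parts of $V_\R$. Suppose that $\varphi_+$ is a lowest weight vector of scalar weight $a$ and that $\varphi_-$ is a highest weight vector of scalar weight $-b$. Let $f_\infty$ be a lowest weight vector of scalar weight $a-b$. Then the integrand in (T3)(c) is bi-invariant under $\Uni(k)$. On the diagonal torus, with entries $e^{\pm t_i}$, it is a positive multiple of
\[
\prod_{i=1}^k(\cosh t_i)^{-a-b}(\cosh t_i)^{-(a-b)}.
\]
Hence condition (c) holds for such data.

\subsection{Proof of Theorem~\ref{main}(2)}
We first assume $m=3k+4$. By Lemma~\ref{border} there are a prime $p$ and a space $U'$ of dimension $k$ in the companion tower of $V_p$. Let $\pi$ be given by Proposition~\ref{siegel}. It has weight $m/2$. At $p$ we have $w^-=k$, so $w^+=m$ by \eqref{conservation}. Thus $\pi_p$ does not lift to $V_{0,p}$, and $\theta_{V_0}(\pi)=0$.

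We apply (T3) with $W=V$. Condition (a) holds since $m/2-k>\frac{k+1}2$, and (b) holds by Lemma~\ref{bound}. For (c), let $\varphi_\infty$ be the Gaussian times a $k\times k$ minor in the positive coordinates. This is a component of the Kudla--Millson form. It has the shape considered in Section~\ref{arch}, with $a=n/2+1$ and $b=\frac12$.

We obtain a nonzero cusp form of $K$-type $\bigwedge^k\C^n$. Its infinitesimal character is $(\frac m2-1,\dots,\frac m2-k,\rho-k,\dots)$, which is that of the trivial representation. By Kuga's lemma it defines a nonzero cuspidal harmonic $k$-form on a congruence quotient.

Now let $m<3k+4$. We add a positive definite space to $V$ to obtain a space $V'$ of dimension $3k+4$. If $k=2$, we choose its discriminant so that $V'$ is not the excluded space of Lemma~\ref{border}. By the above, there is a nonzero cuspidal class $c$ of degree $k$ on a congruence quotient for $V'$.

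We use the automorphic Lefschetz property, proved in \cite{BC} for compact and in \cite{NR} for non-compact quotients. It states that for $k\leq n/2$, a nonzero class of degree $k$ on a congruence quotient for $V'$ has a rational translate whose restriction to the corresponding congruence quotient $X$ for $V$ is nonzero. The translates of $c$ have representatives with compact support, and the map from $X$ is proper. So we obtain a nonzero class on $X$ which has a representative with compact support. It is cuspidal by Lemma~\ref{interior}. \qed

\subsection{Proof of Theorem~\ref{selberg}}
By \cite{BC}, the spectrum of $X$ is contained in
\[
\{j(n-1-j):j\in\Z,\ 0\leq j<\rho\}\cup[\rho^2-\tfrac14,\infty).
\]
For $n\geq7$ the only points of this set below $2n-6$ are $0$ and $n-2$. The first belongs to the constants. The second belongs to $J(0,\rho-1)$, which is not cuspidal by Theorem~\ref{vanishing}, as $m>7$.

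For the converse, let $\pi$ be an irreducible representation of $\Mp_2(\A)$ generated by a holomorphic cusp form of weight $\rho-1\geq2$. All weights in the Weil representation of $V_{0,\R}$ are at least $\rho$, so $\theta_{V_0}(\pi)=0$. We apply (T3) with $k=1$ and $W=V$. Condition (a) concerns the point $z=\rho\geq3$ and follows from the trivial bound for the Satake parameters. Condition (b) follows from Lemma~\ref{bound}. For (c), let $\varphi_\infty$ be the Gaussian times the negative coordinate, so that $a=n/2$ and $b=\frac32$ in Section~\ref{arch}.

The lift is a nonzero $K$-invariant cusp form. Its infinitesimal character is $(\rho-2;\rho-1,\rho-2,\dots)$, which is that of $J(0,\rho-2)$. Its Laplace eigenvalue is therefore $\rho^2-(\rho-2)^2=2n-6$. \qed

\end{document}
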